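\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\jac}{\mathfrak j}
\newcommand{\T}{\mathbb T}
\newcommand{\symb}{\varsigma}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trdeg}{trdeg}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{setting}[defi]{Setting}
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
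\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}

\begin{document}

\title{Symbols and Nakai's Conjecture for Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Nakai's conjecture for local complete intersections in characteristic zero: if all differential operators on such an algebra are generated by functions and vector fields, then the algebra is regular.
The dimension, the codimension and the singular locus are arbitrary.
The proof rests on the symbols of compositions of vector fields and on the closure of vector fields under the bracket.
Along the way, we show that a local complete intersection is regular whenever its module of derivations has finite projective dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
On a smooth affine variety in characteristic zero, every differential operator can be assembled from functions and vector fields \cite[16.11.2]{EGA}.
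The reason is visible on leading terms.
The symbol of an operator is a polynomial in vector fields, and subtracting the corresponding compositions lowers the order.
On a singular variety this procedure can break down, and \emph{Nakai's conjecture}, as stated by Mount and Villamayor \cite{MV}, asserts that a singularity always produces an operator which cannot be assembled in this way.

The conjecture has been proved for irreducible curves \cite{MV}, invariant rings of finite groups \cite{Ish}, monomial rings \cite{Sch}, and varieties with smooth normalization \cite{Tra}.
The closest earlier work concerns special hypersurfaces.
Singh treated plane curves \cite{Sin}, Yau, Zhu and Zuo treated homogeneous isolated singularities (cf.\ the account in \cite[\S1]{LXZ}), and Li, Xiao and Zuo treated isolated singularities of modality at most $2$ \cite{LXZ}.

Our aim is to settle the conjecture for all local complete intersections.
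We write $\Delta(A)$ for the subalgebra of $\Diff(A)$ generated by $A$ and $\Der(A)$.

\begin{theo}\label{theo:main}
Let $A$ be a finitely generated algebra over a field of characteristic zero, and suppose that $A$ is a local complete intersection.
The following are equivalent.
\begin{enumerate}
\item\label{main:1} $A$ is regular;
\item\label{main:2} $\Diff^q(A)=\Diff^1(A)^q$ for all $q\ge1$;
\item\label{main:3} $\Diff(A)=\Delta(A)$.
\end{enumerate}
\end{theo}

Both \eqref{main:2} and \eqref{main:3} appear in the literature as the hypothesis of the conjecture.
Condition \eqref{main:3} is the weaker one, since the symbols of long compositions may cancel and leave an operator of low order.

Such cancellations also appear in the work of Flood, Mantegazza and Winther \cite{FMW}.
They represent differential operators by jets and compute the symbol of a composition of vector fields.
They then obtain the bracket from those combinations of compositions whose symbol vanishes \cite[\S2, \S4, \S5.2]{FMW}.
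Their goal is noncommutative geometry, and the commutative statements which we need are classical.
We use symbols and brackets twice: first to control all cancellations in $\Delta(A)$ along a valuation, and then to express a Jacobian determinant of symbols through brackets.

\subsection{Some implications}
The algebra in Theorem \ref{theo:main} need not be reduced or graded, and its singularities need not be isolated.
We mention three further points.
\begin{itemize}
\item Nakai's conjecture implies the Zariski--Lipman conjecture, which predicts that $A$ is regular if $\Der(A)$ is projective \cite{Bec,Reg}.
A recent preprint \cite{OAI} constructs a singular normal surface with free tangent sheaf.
Such a surface is Gorenstein.
Granting that construction, which we do not use, Theorem \ref{theo:main} cannot be extended to Gorenstein algebras.
\item The Zariski--Lipman conjecture for hypersurfaces is due to Scheja and Storch \cite{SS}, and for local complete intersections to K\"allstr\"om \cite{Kal}.
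Its homological form, attributed to Herzog and Vasconcelos (cf.\ \cite{Vas}), assumes only that $\Der(A)$ has finite projective dimension.
We prove this form for local complete intersections (cf.\ Corollary \ref{cor:HV}), independently of \cite{SS,Kal}.
\item At least $2d-1$ vector fields are needed to span the tangent bundle of a punctured isolated complete intersection singularity of dimension $d\ge2$ (cf.\ Theorem \ref{theo:nosmall}).
\end{itemize}
Our argument gives no bound on the order of an operator outside $\Delta(A)$.
In particular, it does not address Singh's question \cite{Sin} of whether order $2$ suffices for hypersurfaces.

\subsection{Overview of results}
We localize at a generic point of the singular locus and obtain a local ring $R$ of dimension $d$.
The cases $d\le1$ are elementary.
For $d\ge2$, the ring $R$ is a domain, say of transcendence degree $r$.

In \S\ref{s:symbols} we show that, if $\Diff(R)=\Delta(R)$, then $m=r+d-2$ vector fields span the tangent bundle of the punctured spectrum.
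This is one fewer than general position provides.
Together with the Jacobian matrix, these vector fields form a complex
\[
G=(R^m\longrightarrow R^n\longrightarrow R^c),
\]
whose symmetric powers $\Sym^pG$ have cohomology of finite length for $p\ge d-1$.

We then compute their Euler characteristics in two ways.
In \S\ref{s:ci} we use brackets to show that a certain symbol lies in the ideal generated by the maximal minors of the Jacobian matrix.
In \S\ref{s:traces} we deduce from this, through a trace formula, that all these Euler characteristics vanish.
In \S\ref{s:growth} a count of lengths shows that infinitely many of them do not.
The trace formula is independent of vector fields, and its proof is given in Appendix \ref{s:appendix}.

\subsection{Notation}
We fix a field $k$ of characteristic zero.
All base rings are commutative and essentially of finite type over $k$.
Differential operators, derivations (also called vector fields) and K\"ahler forms $\Omega^\bullet$ are taken over $k$.
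For a local ring $(R,\m)$, we denote the residue field by $\kappa$, the punctured spectrum by $U$, and the length by $\ell$.

Complexes are graded cohomologically.
Tensor products, symmetric powers and the supertrace $\str$ follow the Koszul sign rule, with $1$-forms odd.
If $K$ is a bounded complex with cohomology of finite length, we set $\chi(K)=\sum_i(-1)^i\ell(H^i(K))$.

\section{Symbols of compositions of vector fields}\label{s:symbols}
In this section we turn the equality $\Diff(R)=\Delta(R)$ into a statement about vector fields alone.
Complete intersections play no role yet.

\subsection{Representability and growth}
The module of jets $J^q=(A\otimes_kA)/I^{q+1}$, where $I$ is the diagonal ideal, represents differential operators: $\Diff^q(A)\simeq\Hom_A(J^q,A)$, cf.\ \cite[16.8]{EGA}.

\begin{lemma}\label{lemma:rep}\
\begin{enumerate}
\item\label{rep:1} If $\Diff(A)=\Delta(A)$, then $\Diff(A_\p)=\Delta(A_\p)$ for every prime $\p$.
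\item\label{rep:2} If $y_1,y_2$ is a regular sequence in $R$, then left multiplication by $y_1$ is injective on $\Diff(R)$, and left multiplication by $y_2$ is injective on $\Diff(R)/y_1\Diff(R)$.
\end{enumerate}
\end{lemma}
\begin{proof}\
\begin{enumerate}
\item The module $J^q$ is finitely presented and commutes with localization, so $\Diff(A_\p)=A_\p\cdot\Diff(A)$.
\item The first claim is clear. If $y_2P=y_1Q$, then the lift of $P$ to $J^q$ takes values in $y_1R$, and so it is divisible by $y_1$.\qedhere
\end{enumerate}
\end{proof}

Let $F$ be a finitely generated field with transcendence basis $u_1,\dots,u_r$.
The monomials in the $\partial/\partial u_i$ form an $F$-basis of $\Diff(F)$, and the symbol algebra is
\begin{equation}\label{eq:symbolalgebra}
\Sym_F\Der(F)=F[\xi_1,\dots,\xi_r].
\end{equation}
We write $\symb(P)$ for the principal symbol of $P\neq0$.
Commutators induce on \eqref{eq:symbolalgebra} the standard Poisson bracket in the coordinates $(u,\xi)$.
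For $g,g'\in F$ and $\delta,\delta'\in\Der(F)$, it satisfies
\begin{equation}\label{eq:poisson}
\{g,g'\}=0,\qquad \{\delta,g\}=\delta(g),\qquad \{\delta,\delta'\}=[\delta,\delta'].
\end{equation}
The next lemma is the usual bound on Gelfand--Kirillov dimension, cf.\ \cite[Chapters 8 and 15]{MR}.

\begin{lemma}\label{lemma:GK}
Given a finite subset of $\Diff(F)$, the products of at most $q$ of its elements span a $k$-vector space of dimension $O(q^{2r})$.
\end{lemma}
\begin{proof}
Choose a finitely generated subalgebra with fraction field $F$ which contains the coefficients of the given operators.
After inverting one element, it is stable under all $\partial_i=\partial/\partial u_i$.
Let $V\ni1$ be a finite-dimensional generating subspace, and choose $s\ge1$ with $\partial_i(V)\subseteq V^{s+1}$ for all $i$.
By induction, a word of length $q$ in $V$ and the $\partial_i$ lies in $\sum_{|a|\le q}V^{sq}\partial^a$.
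Since $\dim_kV^{sq}=O(q^r)$, the claim follows.
\end{proof}

\subsection{Symbols along a valuation}
Let $R$ be a local domain of dimension $d\geq1$, with fraction field $F$ of transcendence degree $r$.
Thus $\trdeg_k\kappa=r-d$.
Let $B$ be the graded $R$-subalgebra of \eqref{eq:symbolalgebra} generated by $\Der(R)$.
Because of cancellations, we do not know that the symbols of elements of $\Delta(R)$ lie in $B$.
The following substitute will suffice.

\begin{prop}\label{prop:valuation}
Let $\q\supseteq\m B$ be a prime of $B$ of height $1$.
There is a discrete valuation $v$ of the fraction field of $B$, nonnegative on $B$ and with centre $\q$, such that $v(\symb(P))>0$ for all nonzero $P\in\m\Delta(R)$.
\end{prop}
\begin{proof}
Let $W$ be the localization of the normalization of $B$ at a prime over $\q$.
It is a discrete valuation ring, and we take $v$ to be its valuation.
Then $O=W\cap F$ is a discrete valuation ring of $F$ which dominates $R$.

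For $\delta\in\Der(R)$, the derivation $\{\delta,-\}$ preserves $B$ by \eqref{eq:poisson}.
By Seidenberg's theorem \cite{Sei}, a derivation of a Noetherian domain containing $\mathbb Q$ preserves the normalization.
Hence $\{\delta,-\}$ preserves $W$, and $\delta$ preserves $O$.
It follows that the $O$-module $O\cdot\Der(R)\subseteq\Der(F)$ acts on $O$ and is closed under brackets.
It is free, and a basis $\eta_1,\dots,\eta_r$ of it is also an $F$-basis of $\Der(F)$.
Reordering products by means of brackets gives
\[
\Delta(R)\subseteq\sum_aO\,\eta_1^{a_1}\cdots\eta_r^{a_r}.
\]
A nonzero $P\in\m\Delta(R)$ can therefore be written as $\sum_ac_a\eta^a$ with $c_a\in\m O$.
The symbols of the $\eta^a$ are linearly independent over $F$, so no cancellation occurs in this expression.
Thus $\symb(P)$ is the sum of the terms $c_a\symb(\eta^a)$ of highest degree, and each of them has positive valuation.
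\end{proof}

\subsection{Small spanning families}
\begin{defi}
Suppose that $d\ge2$ and that $U$ is regular.
A \emph{small spanning family} consists of $m=r+d-2$ vector fields $\delta_1,\dots,\delta_m\in\Der(R)$ which generate $\Der(R_\p)$ for all $\p\in U$.
\end{defi}

We will use the dimension formula \cite[Theorem 15.6]{Mat}.
If $B'\supseteq R$ is a domain which is finitely generated and of transcendence degree $r$ over $R$, and $\q\subset B'$ is a prime over $\m$, then
\begin{equation}\label{eq:dimension}
\operatorname{ht}\q+\dim B'/\q=r+d.
\end{equation}

\begin{theo}\label{theo:small}
Let $R$ be a local domain of depth at least $2$ such that $U$ is regular.
If $\Diff(R)=\Delta(R)$, then $R$ has a small spanning family.
\end{theo}
\begin{proof}
We first show that $\dim B/\m B\le r+d-2$.
Otherwise, by \eqref{eq:dimension}, there is a prime $\q\supseteq\m B$ of height $1$ with $\dim B/\q=r+d-1$.
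Choose $t_1,\dots,t_{r-d}\in R$ lifting a transcendence basis of $\kappa$.
Choose also $\gamma_1,\dots,\gamma_{r+d-1}\in\Der(R)$ whose images in $B/\q$ are algebraically independent over $\kappa$.

Consider a nontrivial $k$-linear combination of the ordered monomials $t^a\gamma^b\in\Diff(R)$.
The terms with $|b|$ maximal define an element of $B\setminus\q$, which is therefore the symbol of the combination.
By Proposition \ref{prop:valuation}, the monomials $t^a\gamma^b$ are linearly independent modulo $\m\Delta(R)=\m\Diff(R)$.

Now let $y_1,y_2\in\m$ be a regular sequence.
The monomials $y_1^iy_2^jt^a\gamma^b$ are linearly independent over $k$.
Indeed, given a nontrivial relation, Lemma \ref{lemma:rep}.\eqref{rep:2} allows us to cancel the lowest power of $y_1$, reduce modulo $y_1\Diff(R)$, and cancel the lowest remaining power of $y_2$.
This leaves a nontrivial relation among the $t^a\gamma^b$ modulo $\m\Diff(R)$.
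We have thus found $2+(r-d)+(r+d-1)=2r+1$ operators with linearly independent ordered monomials, contradicting Lemma \ref{lemma:GK}.

The algebra $B/\m B$ is generated in degree $1$ over the infinite field $\kappa$.
By Noether normalization and Nakayama's lemma, there are $\delta_1,\dots,\delta_m\in\Der(R)$, possibly with repetitions, such that $B_{q+1}=\sum_a\delta_aB_q$ for large $q$.
For $\p\in U$, the module $\Der(R_\p)$ is free and $B_\p$ is its symmetric algebra.
Reducing the last equality modulo $\p$ shows that the $\delta_a$ generate $\Der(R_\p)$.
\end{proof}

\section{Vector fields on complete intersections}\label{s:ci}
\subsection{The local setting}
The localization of a local complete intersection at a generic point of its singular locus has the following form.

\begin{setting}\label{setting}
Let $(S,\mathfrak n)$ be a regular local ring of dimension $N$, and let $f_1,\dots,f_c\in\mathfrak n^2$ be a regular sequence with $c\ge1$.
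We set $R=S/(f_1,\dots,f_c)$ and $d=N-c$, and we assume that the punctured spectrum $U$ of $R$ is regular.
\end{setting}

We keep this setting for the rest of the paper.
Let $x_1,\dots,x_N$ generate $\mathfrak n$, and let $t_1,\dots,t_e\in S$ lift a transcendence basis of $\kappa$.
Put
\[
x_{N+i}=t_i,\qquad n=N+e,\qquad r=n-c=d+e.
\]
Then $dx_1,\dots,dx_n$ is a basis of $\Omega^1_S$, with dual basis $\partial_1,\dots,\partial_n$.
The Jacobian matrix $M=(\partial_if_j)$ has entries in $\m$ and defines the complex
\[
\T=(R^n\xrightarrow{\ M\ }R^c)
\]
in degrees $0$ and $1$.
We have $H^0(\T)=\Der(R)$, and $M$ is surjective on $U$ by the Jacobian criterion.
Let $\jac$ be the ideal of $c\times c$ minors of $M$.
Its radical is $\m$, and it annihilates $H^1(\T)\ne0$ by Cramer's rule.

Write $df$, $dt$ and $dx$ for the wedge products of all the $df_j$, $dt_i$ and $dx_i$, respectively.
There is a well-defined $R$-linear map
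\begin{equation}\label{eq:w}
w\colon\Omega^d_R\longrightarrow R,\qquad \eta\longmapsto\frac{df\wedge\eta\wedge dt}{dx},
\end{equation}
and its image is contained in $\jac$.

\begin{lemma}\label{lemma:low}
If $d\le1$, then $\Diff(R)\ne\Delta(R)$.
\end{lemma}
\begin{proof}
Lift $\delta\in\Der(R)$ to $S$.
Differentiating the relations $\delta(f_j)\in(f_1,\dots,f_c)$ gives $\delta(M)=HM+MH'$ over $R$, for some square matrices $H$ and $H'$.
Hence $\delta(\jac)\subseteq\jac$.
If $g\in\m$ and $g^j\in\jac$, then $\delta^j(g^j)\in\jac$ is congruent to $j!\,\delta(g)^j$ modulo $g$, so $\delta(g)\in\m$.
Consequently, $\Delta(R)$ preserves every power of $\m$.

If $d=0$, then $R$ has a coefficient field $\kappa\supseteq k$.
The diagonal ideal of $R\otimes_\kappa R$ is nilpotent, so all $\kappa$-linear endomorphisms of $R$ are differential operators.
Since $\m\neq0$, they do not all preserve $\m$.

If $d=1$, then $R$ is reduced.
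Let $\overline R$ be its normalization, and let $g\in\m$ be a nonzerodivisor with $g\overline R\subseteq R$.
For each $j$, the ideal $\{P(g^j)\mid P\in\Diff(\overline R)\}$ of $\overline R$ is stable under derivations and contains a nonzerodivisor.
At each maximal ideal of $\overline R$, some derivation takes a uniformizer to a unit, so this ideal is the unit ideal.
Choose $P$ with $P(g^j)=1$.
Then $gP$ restricts to a differential operator on $R$ which takes $g^j$ to $g$.
It does not preserve $\m^j$ when $j$ is large.
\end{proof}

\subsection{Brackets and the Jacobian ideal}\label{ss:brackets}
In this subsection $d\ge2$.
By Serre's criterion, $R$ is a normal domain, and its fraction field $F$ has transcendence degree $r$.
The line bundle $\Omega^r_U$ has a generator $\vol$ with $df\wedge\vol=dx$, so that $\eta\wedge dt=w(\eta)\vol$ for $\eta\in\Omega_R^d$.

\begin{lemma}\label{lemma:minors}
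Let $g,g'\in R$, and set $(h_1,\dots,h_{e+2})=(g,g',t_1,\dots,t_e)$.
Then $\det(\gamma_a(h_b))\in\jac$ for all $\gamma_1,\dots,\gamma_{e+2}\in\Der(R)$.
\end{lemma}
\begin{proof}
We first recall why $\Omega^{d-2}_R$ has depth at least $2$, cf.\ \cite{Gre}.
The $(d-2)$-th exterior power of the presentation $R^c\to R^n$ of $\Omega_R^1$ is a free complex of length $d-2$ with cokernel $\Omega_R^{d-2}$, and it is a resolution on $U$.
By the acyclicity lemma \cite{PS}, a finite free complex of length at most $\operatorname{depth}R$ which is a resolution on $U$ is a resolution.
This gives the bound on the depth, and hence $H^0(U,\Omega^{d-2})=\Omega_R^{d-2}$.

The interior product of $\vol$ with $\gamma_1\wedge\dots\wedge\gamma_{e+2}$ is therefore a K\"ahler form $\beta\in\Omega_R^{d-2}$.
Since $\beta\wedge dg\wedge dg'\wedge dt=\pm\det(\gamma_a(h_b))\vol$, the determinant equals $\pm w(\beta\wedge dg\wedge dg')\in\jac$.
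\end{proof}

Write $\Sym(R^n)=R[\xi_1,\dots,\xi_n]$, and identify a vector field $\delta$ with its symbol $\sum_i\delta(x_i)\xi_i$.
We set $d\delta=\sum_id(\delta(x_i))\,\xi_i\in\Omega^1_R\otimes R[\xi]$.
We also consider the graded algebra
\[
\Gamma=\bigoplus_{p\ge0}H^0(\Sym^p\T)=R[\xi]\cap\Sym_F\Der(F).
\]

Suppose now that $\delta_1,\dots,\delta_m$ is a small spanning family.
The relations among the $\delta_a$ form a subbundle $V\subseteq\mathcal O_U^m$ of rank $m-r=d-2$.
By Cramer's rule, the line bundle $\Lambda^{d-2}V$ is generated by
\[
\mu=\sum_{|J|=d-2}\mu_J\,\mathbf e_J\in\Lambda^{d-2}R^m,\qquad \mu_J=\operatorname{sgn}(J^c,J)\vol(\delta_{J^c})\in H^0(U,\mathcal O)=R.
\]
Here $\mathbf e_1,\dots,\mathbf e_m$ is the standard basis, $J^c$ is the complement of $J\subseteq\{1,\dots,m\}$, and a subset used as an index denotes the ordered wedge product.
Define
\[
\psi=\sum_{J=\{j_1<\dots<j_{d-2}\}}\mu_J\,d\delta_{j_1}\wedge\dots\wedge d\delta_{j_{d-2}}\in\Omega_R^{d-2}\otimes R[\xi].
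\]
It is clear that $w(dg\wedge dg'\wedge\psi)\in\jac R[\xi]$ for $g,g'\in R$.
Closure under brackets gives the following stronger statement.

\begin{prop}\label{prop:pfaffian}
For all $g,g'\in R$, we have $w(dg\wedge dg'\wedge\psi)\in\jac\,\Gamma_{d-2}$.
\end{prop}
\begin{proof}
With $h_1,\dots,h_{e+2}$ as in Lemma \ref{lemma:minors}, we claim that
\begin{equation}\label{eq:pfaffian}
w(dg\wedge dg'\wedge\psi)=\sum_{|I|=e+2}\pm\det\big(\delta_a(h_b)\big)_{a\in I}\;\Pf\big([\delta_a,\delta_b]\big)_{a,b\notin I}.
\end{equation}
The Pfaffians have size $2d-4$ and entries in $\Der(R)=\Gamma_1$, so they lie in $\Gamma_{d-2}$.
Thus \eqref{eq:pfaffian} and Lemma \ref{lemma:minors} imply the proposition.

We may verify \eqref{eq:pfaffian} over $F$.
There $\mu$ is a multiple of a wedge product of $d-2$ relations.
A relation $\sum_av_a\delta_a=0$ satisfies $\sum_av_a\,d\delta_a=-\sum_adv_a\,\delta_a$.
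Hence $\psi\in\Omega_F^{d-2}\otimes\Sym_F\Der(F)$, and both sides of \eqref{eq:pfaffian} lie in $\Sym_F\Der(F)$.
Choose a transcendence basis $u_1,\dots,u_r$ of $F$ among the $x_i$, and set to zero the variables $\xi_i$ belonging to the other $x_i$.
This identifies $\Sym_F\Der(F)$ with the polynomial ring \eqref{eq:symbolalgebra}, so we may compute in that ring.

Let $D$ be the Jacobian determinant of the $2r$ elements $h_1,\dots,h_{e+2},\delta_1,\dots,\delta_m$ with respect to $(u,\xi)$.
Put $du=du_1\wedge\dots\wedge du_r$.
Laplace expansion along the $r$ columns belonging to $\xi$ gives
\[
D=\pm\sum_J\operatorname{sgn}(J^c,J)\,du(\delta_{J^c})\,\frac{dg\wedge dg'\wedge d\delta_{j_1}\wedge\dots\wedge d\delta_{j_{d-2}}\wedge dt}{du}.
\]
The right side is unchanged when $du$ is replaced by $\vol$.
Thus $D=\pm w(dg\wedge dg'\wedge\psi)$.

On the other hand, the identity $\Pf(XEX^{\mathsf T})=\det(X)\Pf(E)$, applied to the standard symplectic matrix $E$, shows that $\pm D$ is the Pfaffian of the matrix of Poisson brackets of these $2r$ elements.
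By \eqref{eq:poisson}, this matrix has a zero block indexed by the $h_b$.
Expanding along the rows of that block yields \eqref{eq:pfaffian}.
\end{proof}

\section{Traces and Euler characteristics}\label{s:traces}
In this section we convert Proposition \ref{prop:pfaffian} into a numerical statement.

\subsection{Local traces}\label{ss:localtraces}
We call a bounded complex of finite free modules over a local ring \emph{punctual} if its cohomology has finite length.
Such a complex is locally split exact on $U$.
Hence its dual is punctual, and so is its tensor product with any bounded complex of finite free modules.
For punctual $L$, the canonical map $H^i_\m(L)\to H^i(L)$ from local hypercohomology is an isomorphism.

\begin{defi}
Let $K$ be punctual. The \emph{local trace} is the composition
\[
\tr\colon H^i(\End K)\simeq H^i_\m(\End K)\xrightarrow{\ \str\ }H^i_\m(R).
\]
\end{defi}

\begin{lemma}\label{lemma:trace}
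Let $K$ and $L$ be punctual, let $u\colon L\to\End K$ be a chain map, and let $z\in H^i(L)\simeq H^i_\m(L)$.
Then $\tr u(z)=H^i_\m(\str\circ u)(z)$.
In particular, $\tr u(z)$ depends only on $z$ and on the chain map $\str\circ u\colon L\to R$.
\end{lemma}
\begin{proof}
This is the naturality of $H^i_\m\to H^i$.
\end{proof}

Choose bases for the terms of a complex $K$, and let $\varphi$ be the matrix of its differential.
The \emph{Atiyah cocycle} is the entrywise differential
\[
\alpha_K=d\varphi\in\End^1(K)\otimes\Omega^1_R.
\]
It is a cocycle because $\varphi^2=0$, and it is an even element of the differential graded algebra $\End(K)\otimes\Omega^\bullet_R$, in which the forms carry the zero differential.
For punctual $K$, we set
\[
\ch(K)=\tr w(\alpha_K^d)\in H^d_\m(R).
\]

\begin{prop}\label{prop:length}
If $K$ is punctual and $\ch(K)=0$, then $\chi(K)=0$.
\end{prop}

The proof is given in Appendix \ref{s:appendix}.
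The following application already shows how the Jacobian ideal will be used.

\begin{cor}\label{cor:HV}
Let $A$ be a finitely generated $k$-algebra which is a local complete intersection.
If $\Der(A)$ has finite projective dimension, then $A$ is regular.
\end{cor}
\begin{proof}
Otherwise, we localize to Setting \ref{setting}.
The nonzero module $C=H^1(\T)$ has finite length, and $\Der(R)$ is a second syzygy of it.
Hence $C$ has a finite free resolution $K$ of length $d$.
Every element of $\End^d(K)$ is a cocycle, and $w(\alpha_K^d)\in\jac\End^d(K)$.
Since $\jac$ annihilates $H^d(\End K)=\Ext_R^d(C,C)$, we get $\ch(K)=0$.
But $\chi(K)=\ell(C)>0$.
\end{proof}

\subsection{Traces on symmetric powers}\label{ss:sym}
Let $d\ge2$, and suppose that $\delta_1,\dots,\delta_m$ is a small spanning family.
Consider the complex
\[
G=(R^m\xrightarrow{\ \delta\ }R^n\xrightarrow{\ M\ }R^c)
\]
in degrees $-1,0,1$, which contains $\T$ as a subcomplex.
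Set $K_p=\Sym^pG$.
Locally on $U$, the inclusion $V[1]\to G$ is a homotopy equivalence, and hence so is $\Lambda^pV[p]\to K_p$.
This has two consequences.
\begin{itemize}
\item The complex $K_p$ is punctual for $p\ge d-1$.
\item The cocycle $\mu$ defines a chain map $R[d-2]\to K_{d-2}$ which is a quasi-isomorphism on $U$.
\end{itemize}

We identify $K_p$ with the image of the symmetrizer $\Pi_p$ on $G^{\otimes p}$.
For $Y\in\End K_p$ and $Y'\in\End K_q$, let $Y\odot Y'\in\End K_{p+q}$ be the restriction of $\Pi_{p+q}(Y\otimes Y')$.
This product is associative, graded commutative, and compatible with the differentials.
For $X\in\End G$, let $X_{(i)}$ denote its action on the $i$-th factor of $G^{\otimes p}$, and let $\rho(X)\in\End K_p$ be the restriction of $\sum_iX_{(i)}$.
We extend these operations to coefficients in $\Omega_R^\bullet$.

Write $\alpha=\alpha_G$, and note that $\alpha^3=0$ for reasons of degree.
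For $p\ge d-1$ and nonnegative integers $a_1,\dots,a_p$ with sum $d$, we define
\[
\tau(a_1,\dots,a_p)=\tr w(\alpha^{a_1}\odot\dots\odot\alpha^{a_p})\in H^d_\m(R).
\]
Since $\alpha$ is even, $\tau$ is symmetric in its arguments.

\begin{lemma}\label{lemma:recursion}
Let $p\ge d-1$ and $a_1+\dots+a_p+a=d$. Then
\[
(p+1)\,\tau(a_1,\dots,a_p,a)=
\begin{cases}
(p+2-d)\,\tau(a_1,\dots,a_p)&\text{if }a=0,\\[2pt]
\sum_{i=1}^p\tau(a_1,\dots,a_i+a,\dots,a_p)&\text{if }a>0.
\end{cases}
\]
\end{lemma}
\begin{proof}
Let $s_i$ be the transposition of the factors $i$ and $p+1$, so that $(p+1)\Pi_{p+1}=(1+\sum_{i=1}^ps_i)(\Pi_p\otimes1)$.
Extend $Y\in\End K_p$ by zero on the kernel of $\Pi_p$.
For $X\in\End G$, contraction of the last factor gives $\str(s_i(Y\otimes X))=\str(YX_{(i)})$.
Therefore
\[
(p+1)\str(Y\odot X)=\str\big(\str(X)\,Y+Y\rho(X)\big).
\]
Both sides are chain maps on the punctual complex $\End K_p\otimes\End G$.
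By Lemma \ref{lemma:trace}, the corresponding identity holds for the local traces of any cocycle of this complex.
We apply it to $w(Y\otimes\alpha^a)$, where $Y=\alpha^{a_1}\odot\dots\odot\alpha^{a_p}$.
We have
\[
Y\rho(\alpha^a)=\sum_{i=1}^p\alpha^{a_1}\odot\dots\odot\alpha^{a_i+a}\odot\dots\odot\alpha^{a_p}.
\]
Finally, $\str(\alpha^a)=0$ for $a>0$, while $\str(1)=-m+n-c=2-d$.
\end{proof}

\begin{lemma}\label{lemma:key}
For the tuple $(2,1,\dots,1)$ of length $d-1$, we have $\tau(2,1,\dots,1)=0$.
\end{lemma}
\begin{proof}
Consider the subcomplex
\[
L=\Hom(G/\T,\T)\otimes\Hom(K_{d-2},\Sym^{d-2}\T)
\]
of $\End G\otimes\End K_{d-2}$, and the chain map $u\colon L\to\End K_{d-1}$ given by $\odot$.
Every endomorphism in the image of $u$ takes values in $\Sym^{d-1}\T$ and vanishes on $\Sym^{d-1}\T$.
Hence
\begin{equation}\label{eq:strzero}
\str\circ u=0.
\end{equation}
Since $\alpha$ raises the degree, it takes values in $\T$, and $\alpha^2$ vanishes on $\T$.
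Thus
\[
z=w\big(\alpha^2\otimes\alpha^{\odot(d-2)}\big)
\]
is a cocycle of $L$, and $\tau(2,1,\dots,1)=\tr u(z)$.
The complex $L$ is not punctual, so Lemma \ref{lemma:trace} does not apply to it.
We will show that the class of $z$ comes from a punctual complex.

Evaluation at $\mu$ gives a chain map
\[
\operatorname{ev}\colon L\longrightarrow\Hom(G/\T,\T)\otimes\Sym^{d-2}\T\,[2-d],
\]
which is a quasi-isomorphism on $U$.
Write $\alpha^2=\sum_iz_i\otimes dg_i\wedge dg_i'$, with $z_i\in\Hom(R^m,R^c)$ and $g_i,g_i'\in R$.
We have $\alpha^{\odot(d-2)}(\mu)=\pm\psi$ by the definition of $\psi$, and so
\[
\operatorname{ev}(z)=\pm\sum_iz_i\otimes w(dg_i\wedge dg_i'\wedge\psi).
\]
By Proposition \ref{prop:pfaffian}, this is a sum of terms $bz_i\otimes\sigma$, where $b\in\jac$ and $\sigma\in\Gamma_{d-2}$.
Each $\sigma$ is a cocycle of $\Sym^{d-2}\T$.
Each $bz_i$ is a coboundary in $\Hom(G/\T,\T)$, because $\jac$ annihilates $H^1(\T)$.
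Thus $\operatorname{ev}(z)$ is a coboundary.

It follows that the class of $z$ is the image of a class in the punctual complex $L_0=\operatorname{cone}(\operatorname{ev})[-1]$.
Applying Lemma \ref{lemma:trace} to $L_0\to L\to\End K_{d-1}$, and using \eqref{eq:strzero}, we obtain $\tr u(z)=0$.
\end{proof}

\begin{theo}\label{theo:vanishing}
We have $\chi(K_p)=0$ for all $p\ge d-1$.
\end{theo}
\begin{proof}
We first show that all values of $\tau$ vanish.
By Lemma \ref{lemma:recursion}, it suffices to treat tuples of length $d-1$.
Since $\alpha^3=0$, we may assume that all entries are at most $2$.
Such a tuple has $j$ zeros, $j+1$ twos and $d-2-2j$ ones, for some $j\ge0$.
Denote its value by $\tau_j$.
Lemma \ref{lemma:key} gives $\tau_0=0$.

Suppose that $\tau_{j+1}$ is defined, that is, $d-2-2j\ge2$.
Consider the tuple of length $d$ with $j+1$ zeros, $j+1$ twos and $d-2-2j$ ones.
We apply Lemma \ref{lemma:recursion} to it twice, first with $a=0$ and then with $a=1$.
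Comparing the results gives
\[
\tau_j=(j+1)\tau_j+(d-3-2j)\tau_{j+1}.
\]
Since $d-3-2j\ge1$, all $\tau_j$ vanish by induction.

In the monomial bases of $K_p$, we have $\alpha_{K_p}=\rho(\alpha)$.
The elements $\alpha_{(i)}$ commute, so the multinomial theorem yields
\[
\ch(K_p)=\sum_{a_1+\dots+a_p=d}\frac{d!}{a_1!\cdots a_p!}\,\tau(a_1,\dots,a_p)=0.
\]
Proposition \ref{prop:length} completes the proof.
\end{proof}

\section{Nakai's conjecture}\label{s:growth}
\subsection{Growth of the cohomology of the symbol complex}
We keep the hypotheses of \S\ref{ss:sym} and estimate $\chi(K_p)$ directly.
This is where the singularity of $R$ is used, through the fact that $M$ has entries in $\m$.

\begin{lemma}\label{lemma:finite}
The algebra $\Gamma$ is a finite module over its subalgebra $B_0=R[\delta_1,\dots,\delta_m]$.
\end{lemma}
\begin{proof}
The two algebras agree over $U$, so each element of $\Gamma$ is multiplied into $B_0$ by a power of $\m$.
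The normalization $B'$ of $B_0$ is finite over $B_0$, and hence $\dim B'/\m B'\le m=r+d-2$.
By \eqref{eq:dimension}, no prime of $B'$ of height $1$ contains $\m$.
Thus $\Gamma$ lies in the localization of $B'$ at each such prime, and so $\Gamma\subseteq B'$.
\end{proof}

The next proof adapts Serre's argument for the positivity of partial Euler characteristics of Koszul complexes \cite[Chapter IV, Appendix II]{Ser}.

\begin{prop}\label{prop:nonvanishing}
We have $\chi(K_p)\ne0$ for infinitely many $p$.
\end{prop}
\begin{proof}
For $0\le j\le c$, let $\T_j=(R^n\to R^j)$ be given by the first $j$ rows of $M$.
This map is surjective on $U$, so we may define
\[
b_j(p)=\sum_{i\ge1}(-1)^{i-1}\ell\big(H^i(\Sym^p\T_j)\big),\qquad E_j(z)=\sum_{p\ge0}b_j(p)z^p.
\]

The complex $K_p$ is the part of weight $p$ of the Koszul complex of $\delta_1,\dots,\delta_m$ on $\Sym\T$.
It contains the part of weight $p$ of the Koszul complex on $\Gamma$.
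By Lemma \ref{lemma:finite}, the latter Koszul complex has finitely generated cohomology over $R$, so this subcomplex is exact for large $p$.
The quotient has a filtration with graded pieces $\Lambda^iR^m\otimes(\Sym^{p-i}\T/\Gamma_{p-i})[i]$.
Hence
\[
\chi(K_p)=-\sum_{i=0}^m(-1)^i\binom mi b_c(p-i)\qquad\text{for large }p.
\]
Suppose that the proposition fails.
Then $(1-z)^mE_c(z)$ is a polynomial.
Since $m+c=n+d-2$, it follows that
\begin{equation}\label{eq:upper}
\text{the coefficient of $z^p$ in }\frac{E_c(z)}{(1-z)^{c-1}}\text{ is }O(p^{\,n+d-4}).
\end{equation}

For $j\ge1$, there are exact sequences
\[
0\longrightarrow\Sym^{p-1}\T_{j-1}[-1]\longrightarrow\Sym^p\T_j\longrightarrow\Sym^p\T_{j-1}\longrightarrow0.
\]
Let $h_j(p)\ge0$ be the length of the cokernel of the connecting map $H^0(\Sym^p\T_{j-1})\to H^0(\Sym^{p-1}\T_{j-1})$.
It is finite, since this cokernel embeds in $H^1(\Sym^p\T_j)$.
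The long exact sequence gives $b_j(p)=h_j(p)+b_{j-1}(p)-b_{j-1}(p-1)$.
As $E_0=0$, we obtain
\[
\frac{E_c(z)}{(1-z)^{c-1}}=\sum_{j=1}^c\frac{\sum_ph_j(p)z^p}{(1-z)^{j-1}}.
\]
All summands have nonnegative coefficients, so \eqref{eq:upper} implies $h_1(p)=O(p^{n+d-4})$.

However, $h_1(p+1)$ is the length of the cokernel of a map $\Sym^{p+1}R^n\to\Sym^pR^n$ with entries in $\m$.
For each $q$, this map induces a map $\Sym^{p+1}R^n\otimes R/\m^q\to\Sym^pR^n\otimes R/\m^{q+1}$.
Setting $\lambda(q)=\ell(R/\m^q)$ and comparing lengths, we get
\[
h_1(p+1)\ge\binom{p+n-1}{n-1}\Big(\lambda(q+1)-\lambda(q)-\frac{n-1}{p+1}\,\lambda(q)\Big).
\]
For large $q$, the function $\lambda$ is a polynomial of degree $d$, with leading coefficient $a>0$.
If we take $q=\lfloor p/n\rfloor$, the second factor is asymptotic to $a\,(d-\frac{n-1}{n})\,q^{d-1}$.
Thus $h_1(p)$ grows at least as fast as a positive multiple of $p^{n+d-2}$, a contradiction.
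\end{proof}

\subsection{Proof of the main theorem}
\begin{theo}\label{theo:nosmall}
In Setting \ref{setting} with $d\ge2$, there is no small spanning family.
\end{theo}
\begin{proof}
For such a family, Theorem \ref{theo:vanishing} and Proposition \ref{prop:nonvanishing} would contradict each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The implication \eqref{main:1}$\Rightarrow$\eqref{main:2} is \cite[16.11.2]{EGA}, and \eqref{main:2}$\Rightarrow$\eqref{main:3} is clear.
Assume \eqref{main:3}, and suppose that $A$ is not regular.
The localization $R$ of $A$ at a generic point of the singular locus is as in Setting \ref{setting}.
By Lemma \ref{lemma:rep}.\eqref{rep:1}, we have $\Diff(R)=\Delta(R)$, and so Lemma \ref{lemma:low} gives $d\ge2$.
Then $R$ is a normal domain of depth $d$.
By Theorem \ref{theo:small}, it has a small spanning family, contradicting Theorem \ref{theo:nosmall}.
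\end{proof}

\appendix
\section{The length formula}\label{s:appendix}
Here we prove Proposition \ref{prop:length}.
On a smooth space, the formula below is a form of the description of fundamental classes by Ang\'eniol and Lejeune-Jalabert \cite{ALJ}, cf.\ also \cite{LW}.
We prove the version that we need, and then impose one equation at a time.

For $0\le j\le c$, let $S_j=S/(f_1,\dots,f_j)$.
Define $w_j\colon\Omega^{N-j}_{S_j}\to S_j$ as in \eqref{eq:w}, with $df_1\wedge\dots\wedge df_j$ in place of $df$.
For a punctual complex $K$ over $S_j$ with chosen bases, put $\ch(K)=\tr w_j(\alpha_K^{N-j})$.
Local cohomology over all these rings may be computed with respect to $\mathfrak n$.

\subsection{Regular local rings}
\begin{lemma}\label{lemma:regular}
There is a nonzero $\zeta\in H^N_{\mathfrak n}(S)$ such that $\ch(P)=\chi(P)\,\zeta$ for every punctual complex $P$ over $S$.
\end{lemma}
\begin{proof}
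Let $g\colon P\to P'$ be a homotopy equivalence with homotopy inverse $h$.
Put $X=w_0(\alpha_P^N)$ and $X'=w_0(\alpha_{P'}^N)$.
Differentiating the equation which says that $g$ is a chain map shows that $\alpha_{P'}g-g\alpha_P$ is a coboundary.
Hence $X'g$ and $gX$ are cohomologous, and
\[
\tr X'=\tr(X'gh)=\tr(gXh)=\tr(Xhg)=\tr X.
\]
The third equality is Lemma \ref{lemma:trace} for the complex $\Hom(P',P)$.
Thus $\ch$ is invariant under homotopy equivalences, and in particular under changes of bases.

The Atiyah cocycle of the cone of a map between punctual complexes is block triangular.
The block triangular endomorphisms form a punctual complex, on which the supertrace is the sum of the supertraces of the diagonal blocks.
By Lemma \ref{lemma:trace}, $\ch$ is additive on exact triangles.
Since $S$ is regular, each punctual complex is obtained, up to homotopy, by shifts and cones from the Koszul complex $P$ on $x_1,\dots,x_N$.
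It remains to show that $\zeta=\ch(P)$ is nonzero for this $P$.

Here $w_0(\alpha_P^N)$ is $\pm N!$ times the generator of $\Hom(P^{-N},P^0)$.
It lies in the punctual subcomplex $\Hom(P,P^0)=\Hom(P,S)$ of $\End P$.
On this subcomplex, the supertrace is the projection onto degree $0$.
This projection factors through the standard map from $\Hom(P,S)$ to the extended \v Cech complex on $x_1,\dots,x_N$.
Hence $\zeta=\pm N!\,[1/(x_1\cdots x_N)]\ne0$.
\end{proof}

\subsection{Imposing one equation}
\begin{lemma}\label{lemma:step}
Let $1\le j\le c$, and let $K$ be a punctual complex over $S_j$ with $\ch(K)=0$.
Then there is a punctual complex $P$ over $S_{j-1}$ with $\ch(P)=0$ and $\chi(P)=\chi(K)$.
\end{lemma}
\begin{proof}
Write $f=f_j$ and $q=N-j$.
Lift $K$ to a graded free $S_{j-1}$-module $\widetilde K$, and lift its differential to a matrix $\varphi$.
Then $\varphi^2=f\theta$, and $\theta$ commutes with $\varphi$ because $f$ is a nonzerodivisor.
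Define a complex $P$ by
\[
P^i=\widetilde K^i\oplus\widetilde K^{i+1},\qquad\Phi=\begin{pmatrix}\varphi&f\\-\theta&-\varphi\end{pmatrix}.
\]
Reduction of the first component modulo $f$ is a surjective chain map $P\to K$.
A cocycle $(fa,b)$ in its kernel satisfies $b=-\varphi a$, so it equals $\Phi(0,a)$.
Thus $P\to K$ is a quasi-isomorphism, $P$ is punctual, and $\chi(P)=\chi(K)$.

For $X\in\End P$, let $X_{12}$ be its upper right block.
Reducing this block modulo $f$ gives a map $\End P\to\End K$ of degree $-1$ which commutes with the differentials.
In the upper right block of the matrix product $(d\Phi)^{q+1}$, every term involving $d\theta$ contains the $1$-form $df$ twice, and so vanishes.
The remaining terms give
\[
\sum_{i=0}^q(d\varphi)^i\wedge df\wedge(-d\varphi)^{q-i}=(-1)^q(q+1)\,df\wedge(d\varphi)^q.
\]
Therefore the cocycle $Z=w_{j-1}(\alpha_P^{q+1})$ satisfies
\begin{equation}\label{eq:block}
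Z_{12}\equiv\pm(q+1)\,w_j(\alpha_K^q)\pmod f.
\end{equation}

To compare the traces, let $L=(S_{j-1}\xrightarrow{-f}S_{j-1})$, in degrees $0$ and $1$.
For $X\in\End^0P$, we have
\[
\str\big((\Phi X-X\Phi)_{12}\big)=\str\big(\varphi X_{12}+X_{12}\varphi+f(X_{22}-X_{11})\big)=-f\str X.
\]
Hence there is a chain map $\Psi\colon\End P\to L$, given by $X\mapsto\str X$ in degree $0$ and by $X\mapsto\str X_{12}$ in degree $1$.
Regard $Z$ as a class in $H^{q+1}_{\mathfrak n}(\End P)$.
The quasi-isomorphism $L\to S_j[-1]$ takes $\Psi(Z)$ to $\pm(q+1)\ch(K)=0$, by \eqref{eq:block}.
Thus $\Psi(Z)=0$ in $H_{\mathfrak n}^{q+1}(L)$.
The projection $L\to S_{j-1}$ onto degree $0$ takes $\Psi(Z)$ to $\ch(P)$, so $\ch(P)=0$.
\end{proof}

Proposition \ref{prop:length} follows by applying Lemma \ref{lemma:step} for $j=c,\dots,1$, and then Lemma \ref{lemma:regular}.

\end{document}
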